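\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathsf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\bg}{\mathbf g}
\newcommand{\bF}{\mathbf F}
\newcommand{\bL}{\mathbf L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\inte}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{oqn}[thm]{Question}

\title[Prescribed genus beyond positive Ricci curvature]{Minimal surfaces with prescribed genus\\ beyond positive Ricci curvature}
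\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the prescribed genus min-max theorem of Chu, Li and Wang to arbitrary metrics. A topologically essential family of genus $g$ yields a connected minimal surface of genus $g$, with area and index bounds, unless the manifold contains a stable minimal surface of small genus. Examples show that this exception cannot be removed.

As applications, we prove White's conjecture on five minimal tori for all bumpy metrics on $S^3$, and we find minimal surfaces of every genus for bumpy metrics of positive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

Two conjectures have guided the search for minimal surfaces of a given topological type. Yau \cite{Yau82} asked for four embedded minimal spheres in every Riemannian $3$-sphere, and White \cite{Whi89} for five embedded minimal tori. Wang--Zhou found four spheres when the metric is bumpy or Ricci-positive \cite{WZ23}, and two for every metric \cite{WZ26}. In positive genus, White \cite{Whi89} found one torus, Chu--Li \cite{CL24} five, and Li--Wang \cite{LW24} nine for generic metrics. Chu \cite{Chu25} found a surface of each genus, and Chu--Li--Wang \cite{CLW26} four of genus two. All of these results in positive genus assume positive Ricci curvature. So does the general existence theorem of Chu--Li--Wang \cite[Theorem 1.2]{CLW25}. The gluing construction of Chu--Stern \cite{CS25} needs no curvature assumption, but it produces surfaces of large genus. To our knowledge it was not known that a generic $3$-sphere contains even one embedded minimal torus.

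\begin{oqn}\label{q}
Does the min-max theorem of \cite{CLW25} hold without a curvature assumption? If not, what should replace that assumption?
\end{oqn}

We use the setting of \cite{CLW25}, recalled in \S\ref{s:prelim}. Throughout, $M$ is a closed connected orientable $3$-manifold, $g\ge1$, and minimal surfaces are closed and embedded. The set $\cS_{\le g}(M)$ consists of the separating surfaces of genus at most $g$ with finitely many singular points. We call a Simon--Smith family $\Phi:X\to\cS_{\le g}(M)$ \emph{essential} if no deformation via pinch-off processes takes it into $\cS_{\le g-1}(M)$. Put
\[
L_g(\Phi):=\sup\{\area(\Phi(x)):\Phi(x)\text{ has genus }g\}.
\]
The theorem of \cite{CLW25} says that, under positive Ricci curvature, an essential family yields a minimal surface of genus $g$ and area at most $\max_x\area(\Phi(x))$. In general, only the following surfaces can prevent this.

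\begin{defn}\label{d:obstacle}
A \emph{$(g,L)$-obstacle} is a connected minimal surface $\Gamma$ such that either
\begin{enumerate}
\item $\Gamma$ is two-sided and stable, with genus at most $g/2$ and area at most $L$; or
\item $\Gamma$ is one-sided, and its two-sided double cover is stable, with genus at most $g$ and area at most $L$.
\end{enumerate}
\end{defn}

Let $\cM_g(\bg,L,n)$ be the set of connected orientable minimal surfaces in $(M,\bg)$ of genus exactly $g$, area at most $L$ and Morse index at most $n$. In \S\ref{s:cat} we attach to $\Phi$ a topological invariant $\cat(\Phi)$ of Lusternik--Schnirelmann type, which is positive exactly when $\Phi$ is essential.

\begin{thm}\label{t:main}
Let $\bg$ be any metric on $M$, let $\Phi:X\to\cS_{\le g}(M)$ be essential, and let $L\ge L_g(\Phi)$. If $(M,\bg)$ has no $(g,L)$-obstacle, then it contains a connected orientable minimal surface of genus $g$, area at most $L$ and index at most $\dim X$. If all such surfaces are non-degenerate, there are at least $\cat(\Phi)$ of them.
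\end{thm}

Positive Ricci curvature excludes all obstacles. Thus Theorem \ref{t:main} contains the theorem of \cite{CLW25} and adds an index bound to it. The use of $L_g(\Phi)$ in place of the maximal area is due to Chu \cite{Chu25}. The next result answers the first part of Question \ref{q} in the negative, both for non-negative curvature and for generic metrics. It also shows that, for even $g$, the threshold $g/2$ cannot be lowered.

\begin{thm}\label{t:sharp}
\
\begin{enumerate}
\item For each $g\ge1$ there are a metric of non-negative sectional curvature on $S^3$ and an essential family $\Phi:X\to\cS_{\le g}(S^3)$ such that every connected minimal surface of area at most $\max_x\area(\Phi(x))$ is a sphere.
\item Let $g$ be even and let $F$ be the closed orientable surface of genus $g/2$. There are an essential family $\Phi:X\to\cS_{\le g}(F\times S^1)$ and a non-empty open set of metrics, for each of which the only minimal surface of area at most $\max_x\area(\Phi(x))$ is a connected stable surface of genus $g/2$.
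\end{enumerate}
\end{thm}

In $S^3$ we can get around obstacles that are strictly stable spheres. This proves White's conjecture for bumpy metrics.

\begin{thm}\label{t:tori}
Every bumpy metric on $S^3$ admits at least five embedded minimal tori. It suffices that the minimal tori and the stable minimal spheres be non-degenerate. If there is a stable minimal sphere, there are at least six tori.
\end{thm}

\begin{thm}\label{t:genus}
Suppose that each connected stable minimal surface of genus at most $g/2$ in $(S^3,\bg)$ is a strictly stable sphere. Then $(S^3,\bg)$ contains a connected minimal surface of genus $g$ and index at most $2g+3$. In particular, a bumpy metric of positive scalar curvature on $S^3$ admits such a surface for every $g\ge1$.
\end{thm}

The number $2g+3$ is the index of the Lawson surface $\xi_{g,1}$ \cite{KW20}.

\begin{rmk}
We do not prove that \emph{every} metric on $S^3$ admits a minimal torus. By Theorem \ref{t:genus}, a counterexample would have to contain a degenerate stable sphere. We also leave open whether every bumpy $3$-sphere contains a minimal surface of each genus $g\ge2$. A counterexample would have to contain a stable surface with genus between $1$ and $g/2$.
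\end{rmk}

Theorem \ref{t:main} is deduced from its generic case. We call a metric \emph{generic} if all closed immersed minimal surfaces are non-degenerate and the areas of the connected embedded ones are linearly independent over $\Z$. Such metrics are $C^\infty$-dense, by \cite{Whi17} and \cite[Proposition 8.5]{MN21}. Each of them has only finitely many minimal surfaces with given bounds on genus and area \cite[Remark 1.5]{CLW25}.

\begin{thm}\label{t:generic}
Let $\bg$ be generic, let $\Phi:X\to\cS_{\le g}(M)$ be essential, and let $L>L_g(\Phi)$. If there is no $(g,L)$-obstacle, then $\#\cM_g(\bg,L,\dim X)\ge\cat(\Phi)$.
\end{thm}

\subsection{Main ideas}
The argument has three parts.
\begin{enumerate}
\item \emph{Repetitive min-max without curvature.} We follow the scheme of \cite{CL24,CLW25} and quote their genus reduction theorem. The scheme requires each min-max varifold to be connected and of multiplicity one. The genus bound and the theorem of Meeks--Simon--Yau show that any failure produces an obstacle. The index bound adapts a deformation of Marques--Neves \cite{MN16}.
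\item \emph{Capping off stable spheres.} We pass to an innermost ball bounded by a stable sphere, and close it up with a very long cap that narrows very slowly. The new $3$-sphere has no obstacle, and its minimal surfaces of bounded area stay in the old ball. This is a closed variant of Song's cylindrical ends \cite{Son23}, which Wang--Zhou \cite{WZ23} used to find spheres.
\item \emph{Families of quadrics.} As in \cite{CL24}, we use quadrics in $S^3$, together with the fact that surfaces of genus $0$ cannot form a $5$-sweepout. We take quadrics with simple eigenvalues and count through the monodromy of their first homology. One family has $\cat\ge5$. A second has $\cat\ge3$, and the area of its tori is bounded independently of the length of the cap. It is squeezed towards doubled spheres, as in \cite{Chu25}.
\end{enumerate}

\subsection{Organization}
Definitions and quoted results are collected in \S\ref{s:prelim}. In \S\ref{s:main} we deduce Theorem \ref{t:main} from Theorem \ref{t:generic}, which is proved in \S\ref{s:rep}. The cap is built in \S\ref{s:cap} and the quadric families in \S\ref{s:quad}. Theorems \ref{t:tori} and \ref{t:genus} are proved in \S\ref{s:app}, and Theorem \ref{t:sharp} in \S\ref{s:sharp}.

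\section{Preliminaries}\label{s:prelim}

\subsection{Surfaces with singularities and their families}
The following notions are those of \cite[\S2]{CLW25}. A \emph{punctate surface} is a closed set $S\subset M$ of finite area that is a smooth embedded surface off a finite set and that, once its isolated points are discarded, is the common boundary of two complementary open sets, its \emph{sides}. Let $S^\circ$ be the smooth locus. The genus $\fg(S)$ is the supremum of the genera of compact subsurfaces of $S^\circ$, genus being additive over components. The distance $\bF$ is the sum of the varifold distance and the mod $2$ flat distance.

A \emph{Simon--Smith family} is a map $\Phi$ from a finite complex $X$ to punctate surfaces, with continuous area and closed graph. It is required that there be finite sets $P(x)\subset\Phi(x)$ of bounded cardinality, containing the singular points, such that $\Phi(x)\to\Phi(x_0)$ smoothly away from $P(x_0)$ as $x\to x_0$. Such families are $\bF$-continuous, and genus is lower semicontinuous on them. We refine $X$ freely. In particular, for $a<b$ there is a subcomplex between $\{\area\Phi\le a\}$ and $\{\area\Phi<b\}$.

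A \emph{pinch-off process} is a path of punctate surfaces that moves by isotopy except at finitely many points of space-time. At such a point either a neck pinches to a double cone, which may then separate into two discs, or a union of components lying in a ball shrinks to a point \cite[Definition 2.15]{CLW25}. Genus does not increase along these processes, and they can be stopped early or concatenated. A \emph{deformation} of $\Phi$ is a Simon--Smith family $H$ on $[0,1]\times X$ such that $H(0,\cdot)=\Phi$ and each $H(\cdot,x)$ is a pinch-off process.

\subsection{Min-max theorems}
Let $\Lambda(\Phi)$ be the set of families obtained from $\Phi$ by ambient isotopies depending continuously on $x$. The \emph{width} is $\bL(\Phi):=\inf_{\Phi'\in\Lambda(\Phi)}\max_x\area(\Phi'(x))$. Let $\cW_\ell$ be the set of varifolds $\sum m_i|\Gamma_i|$ of mass $\ell$ in which the $\Gamma_i$ are disjoint connected minimal surfaces, $m_i$ is even if $\Gamma_i$ is one-sided, and
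\begin{equation}\label{e:genus}
\sum_{\Gamma_i\text{ two-sided}}m_i\,\fg(\Gamma_i)+\sum_{\Gamma_i\text{ one-sided}}\frac{m_i}{2}\,\fg(\widetilde\Gamma_i)\le g.
\end{equation}
Here $\widetilde\Gamma_i$ is the two-sided double cover. The next theorem has no curvature hypothesis. Its first item rests on \cite{Ket19,WZ23} and also holds for $g=0$.

\begin{thm}[{\cite[Theorems 2.13, 2.14, 2.18 and Proposition 2.19]{CLW25}}]\label{t:minmax}
Let $\Phi:X\to\cS_{\le g}(M)$ be a Simon--Smith family of width $\ell$.
\begin{enumerate}
\item If $\ell>0$, then $\cW_\ell$ contains a varifold whose unstable two-sided components have multiplicity one and whose one-sided components have stable double covers.
\item If $\ell>0$ and $\cW_\ell=\{|\Gamma|\}$, then for each $r>0$ there are $\eta>0$ and $\Phi'\in\Lambda(\Phi)$ such that $\bF(\Phi'(x),\Gamma)<r$ whenever $\area(\Phi'(x))\ge\ell-\eta$.
\item If in addition $\Gamma$ is non-degenerate, then for each $r>0$ there are $\eta>0$ and a deformation from $\Phi$ to a family $\Phi'$ such that $\bF(\Phi'(x),\Gamma)<r$ and $\fg(\Phi'(x))=\fg(\Gamma)$ whenever $\area(\Phi'(x))\ge\ell-\eta$.
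\item If $\ell=0$, then $\Phi$ can be deformed to a family of genus $0$.
\end{enumerate}
\end{thm}

We also need Chu's family. On the unit sphere $S^3\subset\R^4$, we call the sets $\{x_1=c\}$ \emph{slices}.

\begin{thm}[{\cite[Theorem 1.1 and the proof of Theorem 1.2; see \S1.3 there]{Chu25}}]\label{t:chu}
For each $g\ge1$ and $\delta>0$ there is an essential family $\RP^5\times B^{2g-2}\to\cS_{\le g}(S^3)$ in which every member of positive genus is $\delta$-close, as a varifold, to a slice with multiplicity two.
\end{thm}

Hence, if all slices have area at most $w$ in some metric on $S^3$, there is an essential family of dimension $2g+3$ with $L_g<2w+1$ in that metric.

\subsection{Monodromy and category}\label{s:cat}
For a punctate surface $S$ of genus $g$, let $\cH(S)$ be the quotient of $H_1(S^\circ;\Z)$ by the radical of the intersection form. It is free of rank $2g$, and any $2g$ loops in $S^\circ$ with unimodular intersection matrix form a basis.

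If $\Phi:X\to\cS_{\le g}(M)$ is a Simon--Smith family, the set $X_g:=\{x:\fg(\Phi(x))=g\}$ is open. For $x_0\in X_g$, choose a basis of loops avoiding $P(x_0)$. Smooth convergence carries it to a basis of $\cH(\Phi(x))$ for $x$ near $x_0$. In this way the groups $\cH(\Phi(x))$ form a local system on $X_g$. We say that an open set $U\subset X$ is \emph{untwisted} for $\Phi$ if $U\subset X_g$ and every loop in $U$ has trivial monodromy.

\begin{defn}
The number $\cat(\Phi)$ is the least $l\geq 0$ for which there are a deformation $H$ of $\Phi$ and an open cover $U_0,\dots,U_l$ of $X$ such that $H(1,\cdot)$ has genus at most $g-1$ on $U_0$, and $U_1,\dots,U_l$ are untwisted for $\Phi$. If there is no such $l$, we set $\cat(\Phi)=\infty$.
\end{defn}

This number does not depend on the metric, and it vanishes exactly when $\Phi$ is not essential. The following lemma is proved in Appendix \ref{s:appA}.

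\begin{lem}\label{l:untwisted}
Let $\Gamma\subset M$ be a smooth connected separating surface of genus $g$. There is $r>0$ such that, for any Simon--Smith family $\Phi:X\to\cS_{\le g}(M)$, every open subset of $X_g$ on which $\bF(\Phi(x),\Gamma)<r$ is untwisted.
\end{lem}

\section{Proof of Theorem \ref{t:main} via Theorem \ref{t:generic}}\label{s:main}

\begin{lem}\label{l:compact}
Let $\bg_j\to\bg$ smoothly and $L_j\to L$. Suppose that $(M,\bg)$ has no $(g,L)$-obstacle.
\begin{enumerate}
\item For large $j$, $(M,\bg_j)$ has no $(g,L_j)$-obstacle.
\item Any sequence $\Sigma_j\in\cM_g(\bg_j,L_j,n)$ has a subsequence converging smoothly, with multiplicity one, to an element of $\cM_g(\bg,L,n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the curvature estimate for stable surfaces \cite{Sch83}, a sequence of obstacles $\Sigma_j$ subconverges smoothly to a connected minimal surface $\Gamma$. Since $\Sigma_j$ is connected and embedded, it is eventually a graph over $\Gamma$, or else $\Gamma$ is one-sided and $\Sigma_j$ is a graph over $\widetilde\Gamma$. Stability and the bounds on genus and area pass to the limit. In both cases $\Gamma$ is a $(g,L)$-obstacle, a contradiction.

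(2) We use Sharp's compactness theorem for bounded area and index \cite[Theorem A.6]{Sha17}. A subsequence converges to a connected minimal surface $\Gamma$ with some multiplicity $m$, smoothly away from finitely many points. If $m=1$, the convergence is smooth everywhere, and $\Gamma\in\cM_g(\bg,L,n)$. If $m\ge2$, then $\Gamma$ is stable when it is two-sided, and $\widetilde\Gamma$ is stable when it is one-sided.

Suppose $m\ge2$, so that $2\area(\Gamma)\le L$. If $\Gamma$ is two-sided, the top and bottom sheets of $\Sigma_j$ are disjoint copies of $\Gamma$ minus discs, so $2\fg(\Gamma)\le g$. If $\Gamma$ is one-sided, the outermost sheet is a copy of $\widetilde\Gamma$ minus discs, so $\fg(\widetilde\Gamma)\le g$. Either way $\Gamma$ is an obstacle, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $n=\dim X$. Choose generic metrics $\bg_j\to\bg$, and numbers $L_j\to L$ such that $L_j$ exceeds the value of $L_g(\Phi)$ in the metric $\bg_j$. By Lemma \ref{l:compact}(1) and Theorem \ref{t:generic}, for large $j$ we have
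\[
\#\cM_g(\bg_j,L_j,n)\ge\cat(\Phi)\ge1.
\]
Lemma \ref{l:compact}(2) shows that $\cM_g(\bg,L,n)$ is non-empty and compact.

If its elements are non-degenerate, it is finite. For large $j$, every element of $\cM_g(\bg_j,L_j,n)$ is smoothly close to one of them. By the implicit function theorem, at most one $\bg_j$-minimal surface is close to each. Hence $\#\cM_g(\bg,L,n)\ge\cat(\Phi)$.
\end{proof}

\section{Proof of Theorem \ref{t:generic}: repetitive min-max}\label{s:rep}

\subsection{A single stage}
In this subsection $\bg$ is generic, there is no $(g,L)$-obstacle, and $\Phi:X\to\cS_{\le g}(M)$ has width $\ell\in(0,L]$.

\begin{lem}\label{l:connected}
We have $\cW_\ell=\{|\Gamma|\}$ for a connected separating minimal surface $\Gamma$ of genus at most $g$.
\end{lem}

\begin{proof}
Let $W=\sum m_i|\Gamma_i|$ be given by Theorem \ref{t:minmax}(1). By \eqref{e:genus}, a one-sided component would be an obstacle. So would a two-sided component with $m_i\ge2$.

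Suppose that $W$ has two components $\Gamma_1,\Gamma_2$. By \eqref{e:genus} we may assume that $\fg(\Gamma_1)\le g/2$. Cut $M$ along $\Gamma_1\cup\Gamma_2$, and let $\Omega$ be a piece whose boundary contains a copy of each. The copy of $\Gamma_1$ is non-zero in $H_2(\Omega;\Z_2)$, and $\partial\Omega$ is minimal. Minimize area in $\Omega$ in the isotopy class of this copy. By Meeks--Simon--Yau \cite[Theorem 1, Remark 3.27 and \S6]{MSY82}, the limit is a sum of disjoint minimal surfaces with multiplicities, with the following properties:
\begin{itemize}
\item it has the same mod $2$ homology class as $\Gamma_1$, and mass at most $\area(\Gamma_1)$;
\item its one-sided components have even multiplicity;
\item its two-sided components are stable and have genus at most $\fg(\Gamma_1)$.
\end{itemize}
Since the homology class is non-zero, some component is two-sided. That component is an obstacle, a contradiction.

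Thus $W=|\Gamma|$ with $\Gamma$ connected and two-sided. Linear independence of areas gives $\cW_\ell=\{|\Gamma|\}$. By Theorem \ref{t:minmax}(2), $\Gamma$ is a flat limit of boundaries, so it separates.
\end{proof}

\begin{lem}\label{l:index}
The index of $\Gamma$ is at most $\dim X$.
\end{lem}

\begin{proof}
Suppose the index is $k>\dim X$. Extend $k$ orthonormal negative eigensections to vector fields $Y_i$ on $M$. For $v$ in the closed unit ball of $\R^k$, let $F_v$ be the time-one flow of $\sum v_iY_i$, and put $A_S(v):=\area(F_v(S))$. The function $A_S$ depends continuously, in $C^2$, on the varifold $|S|$. Moreover, $A_\Gamma$ has a non-degenerate maximum $\ell$ at $0$. After scaling down the $Y_i$, we therefore find $c,r>0$ such that $\bF(S,\Gamma)<r$ implies
\[
D^2A_S\le-2c,\qquad \max A_S\le \ell+c/8,\qquad |m(S)|<1/4.
\]
Here $m(S)$ is the unique maximum point of $A_S$; it is continuous in $S$. In particular, $A_S(v)<\ell$ when $|v-m(S)|\ge1/2$.

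Take $\Phi'$ and $\eta$ from Theorem \ref{t:minmax}(2). Write $\alpha(x):=\area(\Phi'(x))$, $A_x:=A_{\Phi'(x)}$ and $m(x):=m(\Phi'(x))$. Choose a subcomplex $Y$ with
\[
\{\alpha\ge\ell-3\eta/4\}\subset Y\subset\{\alpha\ge\ell-\eta\}.
\]
As $\dim Y<k$, we can approximate $m|_Y$ uniformly by a continuous map $\tilde m:Y\to\R^k\setminus\{0\}$. Put $w:=m-\tilde m$ and $u:=-\tilde m/|\tilde m|$, so that $w=m+|\tilde m|u$. By concavity, $s\mapsto A_x(w+su)$ decreases for $s\ge0$ while the argument stays in the ball. Take the approximation so close that $|w|<1/4$ and $A_x(sw)\le\alpha(x)+\eta/8$ for $0\le s\le1$.

Let $\chi_1,\chi_2:X\to[0,1]$ be continuous functions such that
\begin{itemize}
\item $\chi_1=0$ on $\{\alpha\le\ell-3\eta/4\}$ and $\chi_1=1$ on $\{\alpha\ge\ell-\eta/2\}$;
\item $\chi_2=0$ on $\{\alpha\le\ell-\eta/2\}$ and $\chi_2=1$ on $\{\alpha\ge\ell-\eta/4\}$.
\end{itemize}
Set $v:=\chi_1w+\frac12\chi_2u$ on $Y$, and $v:=0$ elsewhere. Where $\chi_2=1$ we have $|v-m|\ge1/2$, so $A_x(v)<\ell$. At all other points $A_x(v)\le\alpha(x)+\eta/8<\ell$. Thus $x\mapsto F_{v(x)}(\Phi'(x))$ lies in $\Lambda(\Phi)$ and has maximal area less than $\ell$, which is impossible.
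\end{proof}

\subsection{Removing the part of high area}
The next lemma holds in any metric.

\begin{lem}\label{l:cut}
Let $\Phi:X\to\cS_{\le g}(M)$ be a Simon--Smith family.
\begin{enumerate}
\item If $\Phi$ can be deformed to $\Phi'$, then $\cat(\Phi)\le\cat(\Phi')$.
\item Let $a<b$, let $Y$ be a subcomplex containing $\{\area\Phi\le b\}$, and put $V:=\{\area\Phi>a\}$. If $\Phi$ has genus at most $g-1$ on $V$, then $\cat(\Phi)\le\cat(\Phi|_Y)$. If $V$ is untwisted, then $\cat(\Phi)\le\cat(\Phi|_Y)+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $H$ be the deformation, and let $U$ be untwisted for $\Phi'$. Since genus does not increase, $H$ has genus $g$ on all of $[0,1]\times U$. The local systems of $\Phi$ and $\Phi'$ on $U$ are then isomorphic, so $U$ is untwisted for $\Phi$. Now concatenate deformations.

(2) Let $H$ and $U_0,\dots,U_l$ realize $\cat(\Phi|_Y)$. Put $O:=\{\area\Phi<(a+b)/2\}$. Choose a continuous $\chi:X\to[0,1]$ equal to $1$ on $O$ and to $0$ on $\{\area\Phi\ge b\}$. Deform $\Phi$ by $H(\chi(x)t,x)$ on $Y$, and keep it fixed elsewhere. The sets $U_i\cap O$ and $V$ form an open cover of $X$. In the first case, merge $V$ with $U_0\cap O$. In the second, count it as one more untwisted set.
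\end{proof}

\subsection{Completion of the proof}
Put $n=\dim X$. Apply Lemma \ref{l:cut}(2) with $L_g(\Phi)<a<b<L$ and $Y\subset\{\area\Phi<L\}$. It then suffices to prove
\begin{equation}\label{e:induct}
\cat(\Psi)\le\#\cM_g(\bg,\bL(\Psi),n)
\end{equation}
for every family $\Psi$ of genus at most $g$, dimension at most $n$ and width less than $L$. By Lemma \ref{l:connected} and genericity, such widths take finitely many values. We induct on the width $\ell$. If $\ell=0$, then $\cat(\Psi)=0$ by Theorem \ref{t:minmax}(4).

Let $\ell>0$, and let $\Gamma$ be given by Lemma \ref{l:connected}. Apply Theorem \ref{t:minmax}(3) to obtain $\Psi'$ and $\eta$, taking $r$ from Lemma \ref{l:untwisted} if $\fg(\Gamma)=g$. Put $a=\ell-\eta$ and $b=\ell-\eta/2$, and choose a subcomplex $Y$ between $\{\area\Psi'\le b\}$ and $\{\area\Psi'<\ell\}$. The family $\Psi'|_Y$ has width less than $\ell$, so it satisfies \eqref{e:induct}.

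If $\fg(\Gamma)<g$, Lemma \ref{l:cut} gives $\cat(\Psi)\le\cat(\Psi'|_Y)$. If $\fg(\Gamma)=g$, it gives $\cat(\Psi)\le\cat(\Psi'|_Y)+1$. In the latter case $\Gamma$ belongs to $\cM_g(\bg,\ell,n)$ by Lemma \ref{l:index}, and it is not counted at the smaller width. This proves \eqref{e:induct} and Theorem \ref{t:generic}. \qed

\section{Capping off a stable sphere}\label{s:cap}

\subsection{Innermost balls}

\begin{lem}\label{l:inner}
Suppose that $(S^3,\bg)$ contains a stable minimal sphere and that all such spheres are strictly stable. Then there are two closed balls with disjoint interiors, each bounded by a stable minimal sphere and containing none in its interior.
\end{lem}

\begin{proof}
A stable sphere bounds two balls. We claim that each contains a ball of the required kind. If not, there is a sequence of balls with $N_{j+1}\subset\inte N_j$, all bounded by stable spheres. By \cite{Sch83}, these spheres have uniformly bounded curvature. The volumes of the $N_j$ converge. After dropping finitely many terms, we may therefore assume that for all $j>1$ the connected region $R:=N_1\setminus\inte N_j$ contains no geodesic ball of radius $\rho$. Here $\rho$ is as small as we wish.

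Let $p\in\partial R$. The ball of radius $\rho$ tangent to $\partial R$ at $p$, on the side of $R$, misses the local sheet through $p$. So it meets another sheet of $\partial R$. Disjoint sheets of bounded curvature at distance $O(\rho)$ have tangent planes differing by $O(\sqrt\rho)$. Hence the inward normal geodesic from $p$ first returns to $\partial R$ after length $O(\rho)$, and it does so almost orthogonally. The first return map $\iota:\partial R\to\partial R$ is thus a local diffeomorphism with Jacobian between $1/2$ and $2$.

The segments issuing from $\partial N_j$ fill an open and closed subset of $R$, so they fill $R$. It follows that $\iota$ maps $\partial N_j$ onto $\partial N_1$. A covering map between spheres is a diffeomorphism, so $\area(\partial N_j)\le2\area(\partial N_1)$.

A subsequence of the distinct spheres $\partial N_j$ now converges smoothly to a stable sphere. The multiplicity is one, because $S^3$ contains no one-sided surface. The limit is therefore degenerate, a contradiction.
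\end{proof}

\subsection{The cap}

\begin{prop}\label{p:cap}
Let $N\subset(S^3,\bg)$ be a closed ball with strictly stable minimal boundary $\Gamma$. There is $w>0$ with the following property. For all $g$ and $L$ there are a metric $\hat\bg$ on $S^3$ and an open set $O\subset S^3$, isometric to an open subset of $(\inte N,\bg)$, such that:
\begin{enumerate}
\item every slice has $\hat\bg$-area at most $w$;
\item every connected $\hat\bg$-minimal surface of genus at most $g$ and area at most $L$ lies in $O$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Construction.} Let $\phi>0$ be the first eigenfunction of the Jacobi operator of $\Gamma$, and let $\nu$ be the outward normal of $N$. For small $t_0$, the surfaces $\exp(t\phi\nu)$ with $-t_0\le t\le0$ foliate a collar in $N$. Following their orthogonal trajectories, we write
\[
\bg=\psi^2dt^2+e^{2v}k_t\quad\text{on }\Gamma\times[-t_0,0],
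\]
where each metric $k_t$ has the area form of $\Gamma$. The leaves have mean curvature $2\psi^{-1}\partial_tv$. Thus $v=\partial_tv=0$ at $t=0$. By strict stability, $\partial_tv<0$ and $v>0$ for $t<0$.

Extend $\psi$ and $k_t$ smoothly to $t\ge0$, keeping the area form of $k_t$ fixed. By Moser's lemma, we can arrange that $\psi=1$ and that $k_t$ is a fixed round metric for $t\ge1$. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. For large $j$ put
\[
v_j:=\chi(jt)\,v+\omega_j(t),\qquad \bg_j:=\psi^2dt^2+e^{2v_j}k_t .
\]
Here $\omega_j=0$ for $t\le-1/j$, $\omega_j'<0$ for $t>-1/j$, and $\|\omega_j\|_{C^2([-t_0,j])}\to0$. Beyond $t=j$ we choose $\omega_j$ so that the metric closes up smoothly at a pole. Together with $\bg$ on the rest of $N$, this defines a Riemannian $3$-sphere $(M_j,\bg_j)$. It has the following properties.
\begin{itemize}
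\item We have $\partial_tv_j<0$. Hence each region $\{t\ge s\}$ with $s\ge-t_0$ is strictly mean convex.
\item Since $v=O(t^2)$, the metrics are uniformly bounded in $C^2$ on $N\cup\{t\le j\}$. They converge locally in $C^1$ to a $C^1$ metric $\bg_\infty$.
\item The limit equals $\bg$ on $N$. It is smooth on $\{t>0\}$, where its leaves are minimal.
\end{itemize}

Extend the leaves to a foliation of the ball $N_0:=N\setminus\{t>-t_0\}$ by concentric spheres, independently of $j$. Let $w$ be the largest area of a leaf in $N_0$. Since $v_j$ decreases in $t$, all leaves in $M_j$ have area at most $w$. Every diffeomorphism of $S^2$ is isotopic to an isometry \cite{Sma59}, so some diffeomorphism $S^3\to M_j$ takes slices to leaves. This gives (1).

\medskip
\textbf{Step 2. Confinement.} We claim that (2) holds for large $j$ with $O:=N\setminus\{t\ge-1/j\}$. Otherwise, along a subsequence, there are connected $\bg_j$-minimal surfaces $\Sigma_j$ of genus at most $g$ and area at most $L$ that meet $\{t\ge-1/j\}$. The maximum principle, applied at a minimum of $t$, shows that $\Sigma_j$ meets $N_0$. The monotonicity formula holds uniformly in $j$. Since $\Sigma_j$ is connected, it therefore lies in $N\cup\{t\le T\}$ for some $T$ independent of $j$.

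The Gauss equation and the Gauss--Bonnet theorem bound $\int_{\Sigma_j}|A|^2$ uniformly. Because the $\bg_j$ are bounded in $C^1$, the same is true in a fixed smooth background metric. By Allard's compactness theorem \cite{All72}, a subsequence converges to an integral varifold $V$. It is stationary for $\bg_\infty$, by the $C^1$ convergence. Monotonicity also gives $\Sigma_j\to\spt V$ in Hausdorff distance. So $\spt V$ is connected and meets both $N_0$ and $\{t\ge0\}$.

Let $s\ge0$ be the maximum of $t$ on $\spt V$. If $s>0$, the metric $\bg_\infty$ is smooth near the minimal leaf $\{t=s\}$. If $s=0$, then $V$ is supported in $N$. The first variation depends only on the $1$-jet of the metric along the support, so in this case $V$ is stationary in the smooth manifold $(S^3,\bg)$.

In both cases, a stationary integral varifold touches a connected minimal surface from one side, in a smooth metric. By the strong maximum principle \cite[Theorem 4]{Whi10}, that surface is a connected component of the support. Thus $\spt V=\{t=s\}$, which misses $N_0$. This is a contradiction.
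\end{proof}

\section{Families of quadrics}\label{s:quad}

\subsection{The genus of a quadric}
Let $Q$ be a quadratic form on $\R^4$ with eigenvalues $\lambda_1<\dots<\lambda_4$. We identify it with its symmetric matrix and put $Q_\mu:=Q-\mu|\cdot|^2$. Consider
\[
P(x)=Q(x)-2\langle a,x\rangle+a_0,\qquad S=\{P=0\}\cap S^3 .
\]
If $\mu$ is not an eigenvalue, set $c(\mu):=(Q-\mu)^{-1}a$ and $d(\mu):=a_0+\mu-\langle a,c(\mu)\rangle$. Then
\begin{equation}\label{e:square}
P(x)=Q_\mu(x-c(\mu))+d(\mu)\ \text{ on }S^3,\qquad d'(\mu)=1-|c(\mu)|^2 .
\end{equation}
If $a\ne0$, the function $|c|^2$ is strictly convex on each interval of its domain.

The critical points of $P|_{S^3}$ are the unit vectors $x$ with $(Q-\mu)x=a$ for some $\mu$. At most $14$ values of $\mu$ occur, and each gives at most two points. So $S$ has a bounded number of singular points. By Crofton's formula, its area in a ball of radius $\rho$ is at most $C\rho^2$. It follows that any compact continuous family of such zero sets is a Simon--Smith family. The same holds if we also allow the zero sets of non-zero affine functions.

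\begin{lem}\label{l:quadric}
We have $\fg(S)\le1$. If $\fg(S)=1$, there is a unique $\mu\in(\lambda_2,\lambda_3)$ with $|c(\mu)|<1$ and $d(\mu)=0$. It depends continuously on $P$, and $S$ is the smooth torus $\{x\in S^3:Q_\mu(x-c(\mu))=0\}$.
\end{lem}

\begin{proof}
First suppose that $a$ has a non-zero component along every eigenvector. The critical points are then the points $c(\mu)$ with $|c(\mu)|=1$, and the critical values are the corresponding $d(\mu)$. If $c_1,c_2$ are critical points with $\mu_1<\mu_2$, then \eqref{e:square} gives
\[
2\big(P(c_2)-P(c_1)\big)=(Q_{\mu_1}-Q_{\mu_2})(c_2-c_1)=(\mu_2-\mu_1)|c_2-c_1|^2>0 .
\]
So the critical values are ordered like the numbers $\mu$. Each of the two unbounded intervals contributes one critical point. These are the minimum and the maximum, and they are non-degenerate.

For $k=1,2,3$, the set $I_k:=\{\mu\in(\lambda_k,\lambda_{k+1}):|c(\mu)|\le1\}$ is a closed interval, possibly empty, on which $d$ increases. The intervals $d(I_k)$ are disjoint, and their endpoints are the remaining critical values. Let $0$ be a regular value in the range of $P$. There are two cases.
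\begin{itemize}
\item If $0\in d(I_k)$, then $S$ is cut out by a cone whose vertex lies inside the unit ball. Radial projection from the vertex gives $S\cong S^{k-1}\times S^{3-k}$.
\item Otherwise, replace $a$ by $sa$ and let $s$ increase from $1$. The $I_k$ shrink continuously until they vanish, and the critical values remain distinct. So we can follow a regular value continuously in $s$, staying outside the $d(I_k)$. For large $s$ only the two extrema remain. Hence $S$ is a sphere.
\end{itemize}
For a dense set of $(a,a_0)$ we have now shown that $\fg(S)\le1$, with equality only if $0\in d(I_2)$. Lower semicontinuity gives $\fg(S)\le1$ in general.

Suppose $\fg(S)=1$, and take $a^n\to a$ with all components non-zero. By lower semicontinuity there is $\epsilon>0$ such that, for large $n$, all levels in $[-\epsilon,\epsilon]$ of the corresponding function $P_n$ have genus one. Thus $[-\epsilon,\epsilon]\subset d_n(I_2^n)$. Since $0\le d_n'\le1$ on $I_2^n$, the zero $\mu_n$ of $d_n$ satisfies $[\mu_n-\epsilon,\mu_n+\epsilon]\subset I_2^n$.

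A limit $\mu$ of the $\mu_n$ lies in $(\lambda_2,\lambda_3)$ and satisfies $d(\mu)=0$, and $|c|\le1$ near $\mu$. As $|c|^2$ is either zero or strictly convex, $|c(\mu)|<1$. Uniqueness and continuity follow because $d'>0$ on the interval $\{|c|<1\}\cap(\lambda_2,\lambda_3)$.
\end{proof}

\subsection{A lower bound for the category}
From now on cohomology has $\Z_2$ coefficients. Identify $\R^4$ with the quaternions, with $x_1=\operatorname{Re}x$. For unit imaginary $u,v$, put $Q_{u,v}(x):=\langle ux,xv\rangle$. This is the form of the symmetric involution $J_{u,v}x=-uxv$, whose eigenvalues are $1,1,-1,-1$. The zero sets of the $Q_{u,v}$ in $S^3$ are the Clifford tori. They are parametrized by $([u],[v])\in\cC:=\RP^2\times\RP^2$. Let $\alpha,\beta\in H^1(\cC)$ be the generators coming from the two factors.

The group $\pi_1(\cC)=\Z_2^2$ acts faithfully on the integral first homology of the torus. Indeed, for $u=v=i$ the torus is $\{z+wj:|z|=|w|\}$. The two generators act by left and by right multiplication by $j$, that is, by $(z,w)\mapsto(-\bar w,\bar z)$ and $(z,w)\mapsto(-w,z)$. These maps and their composite are non-trivial on homology.

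Let $B$ be a closed manifold. Suppose we are given, continuously in $b\in B$, a line $\ell_b$ spanned by a quadratic form with simple eigenvalues. Let $\mathcal A$ be the $5$-dimensional space of affine functions on $\R^4$, and let $p:X\to B$ be the $\RP^5$-bundle $\mathbb P(\mathcal A\oplus\ell)$. By Lemma \ref{l:quadric}, taking zero sets defines a Simon--Smith family
\[
\Phi_B:X\to\cS_{\le1}(S^3).
\]
The two highest and the two lowest eigenvalues determine an orthogonal splitting $\R^4=E_+\oplus E_-$. Define $\kappa:B\to\cC$ by sending $b$ to the Clifford torus $\{|x_+|=|x_-|\}$ of this splitting.

\begin{prop}\label{p:LS}
If $\gamma_1,\dots,\gamma_m\in H^1(\cC)$ and $\kappa^*(\gamma_1\cdots\gamma_m)\ne0$, then $\cat(\Phi_B)\ge m+1$.
\end{prop}

\begin{proof}
A member of genus one has the form $\{Q_\mu(x-c)=0\}$ with $|c|<1$. Move $(Q_\mu,c)$ linearly to $(|x_+|^2-|x_-|^2,0)$. This is an isotopy of smooth tori, and it is continuous in the parameter by Lemma \ref{l:quadric}. So the local system of $\Phi_B$ is the pull-back under $\kappa p$ of the one on $\cC$. By faithfulness, $\kappa p$ sends each loop in an untwisted set $U$ to a null-homotopic loop. Hence $(\kappa p)^*\gamma|_U=0$ for all $\gamma\in H^1(\cC)$.

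For a Simon--Smith family, let $\lambda\in H^1$ classify the double cover given by choosing a side. This is the class that defines Almgren--Pitts sweepouts, and deformations preserve it. For $\Phi_B$ it is the tautological class of the projective bundle. The Leray--Hirsch theorem gives
\begin{equation}\label{e:LH}
\lambda^5\cdot(\kappa p)^*(\gamma_1\cdots\gamma_m)\ne0 .
\end{equation}

On the other hand, $\lambda^5=0$ for any family of genus $0$ in $S^3$, as observed in \cite[\S3.5]{CL24}. Otherwise its width in the round metric would be at least the fifth Almgren--Pitts width, which is $2\pi^2$ \cite{Nur16}. But minimal spheres in the round metric are great spheres \cite{Alm66}, which are unstable and pairwise intersecting. So Theorem \ref{t:minmax}(1) shows that a positive width equals $4\pi<2\pi^2$.

Suppose $\cat(\Phi_B)\le m$. Take a corresponding cover $U_0,\dots,U_m$, allowing empty sets. Choose a subcomplex $Z\subset U_0$ whose interior, together with $U_1,\dots,U_m$, still covers $X$. Then $\lambda^5$ vanishes on $Z$, and $(\kappa p)^*\gamma_i$ vanishes on $U_i$. So the product in \eqref{e:LH} is zero, a contradiction.
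\end{proof}

\subsection{Two families}
Let $\mathcal V$ be the manifold of orthonormal pairs $(u,u')$ of imaginary quaternions, and let $\mathcal F$ be the flag manifold of pairs $([u],[u'])$. Let $\alpha,\alpha'\in H^1(\mathcal F)$ be the Stiefel--Whitney classes of the two lines. Then $\xi:=\alpha+\alpha'$ is the class of the third line. In $H^*(\mathcal F)$ we have $\xi^3=0$, and $\alpha^2\xi$ is the non-zero class of top degree $3$.

\begin{prop}\label{p:five}
There is a Simon--Smith family in $\cS_{\le1}(S^3)$ with $\cat\ge5$.
\end{prop}

\begin{proof}
For $(u,u',v,v')\in\mathcal V\times\mathcal V$, the involutions $J_{u,v}$ and $J_{u',v'}$ commute and have traceless product. So $Q:=2Q_{u,v}+Q_{u',v'}$ has eigenvalues $\pm3,\pm1$, and $E_\pm$ are the eigenspaces of $J_{u,v}$. Changing an even number of the four signs changes $Q$ at most by a sign. Let $B$ be the quotient of $\mathcal V\times\mathcal V$ by these changes, with $\ell=\R Q$. Then $\kappa=([u],[v])$.

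The map $B\to\mathcal F\times\mathcal F$ is the double cover with class $\xi+\zeta$. Here $\beta,\zeta$ denote the classes $\alpha,\xi$ of the second factor. By the Gysin sequence, the kernel of the pull-back is the ideal generated by $\xi+\zeta$. The class $z:=\xi^2+\xi\zeta+\zeta^2$ annihilates this ideal, because $z(\xi+\zeta)=\xi^3+\zeta^3=0$. However,
\[
z\,\alpha^2\beta^2=(\alpha^2\xi)(\beta^2\zeta)\ne0.
\]
So $\alpha^2\beta^2$ is not in the ideal, and $\kappa^*(\alpha^2\beta^2)\ne0$. Now apply Proposition \ref{p:LS}.
\end{proof}

\begin{prop}\label{p:three}
Suppose that all slices have area at most $w$ in a metric on $S^3$. Then there is a Simon--Smith family $\Phi$ in $\cS_{\le1}(S^3)$ with $\cat(\Phi)\ge3$ and $L_1(\Phi)\le4w+1$.
\end{prop}

\begin{proof}
Take $B=\mathcal F$ and, for small $\theta>0$, let $\ell$ be spanned by
\[
Q(x)=x_1^2+\theta\big(\langle x,u\rangle^2-\langle x,u'\rangle^2\big).
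\]
The eigenvalues are $-\theta,0,\theta,1$, and $E_+=\operatorname{span}(1,u)$. So $\kappa=([u],[u])$ and $\kappa^*\alpha^2\ne0$. Proposition \ref{p:LS} gives $\cat(\Phi_B)\ge3$.

Let $S$ be a member of genus one. Lemma \ref{l:quadric} applies with $0<\mu<\theta$, so $S$ lies in a slab $\{|x_1-c_1|\le C\sqrt\theta\}$. Fix $\rho$ so small that the $\rho$-balls about the poles $\pm1$ contain area at most $1/2$ of any member. Outside these balls use coordinates $(x_1,\omega)$ with $\omega\in S^2\subset\R^3$. The area element of $S$ is at most
\[
|\sigma_{x_1}|+C_\rho\sum_{i=1}^3|dx_1\wedge d\omega_i|,
\]
where $\sigma_{x_1}$ is the area form of the slice at height $x_1$, pulled back by $\omega$.

The fibres of $\omega$ and of each map $(x_1,\omega_i)$ lie on round circles. By B\'ezout's theorem, almost every fibre meets $S$ in at most four points. So, as $\theta\to0$, the first term integrates to at most $4w+o(1)$ and the others to $O(\sqrt\theta)$, uniformly in $S$. For small $\theta$ we get $\area(S)\le4w+1$.
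\end{proof}

\section{Proof of Theorems \ref{t:tori} and \ref{t:genus}}\label{s:app}

There are no one-sided closed surfaces in $S^3$. So every obstacle there is two-sided, and a $(1,L)$-obstacle is a stable sphere.

\begin{proof}[Proof of Theorem \ref{t:tori}]
If there is no stable minimal sphere, apply Theorem \ref{t:main} to the family of Proposition \ref{p:five}. This gives five tori.

Otherwise, let $N$ be one of the two balls of Lemma \ref{l:inner}. Take $w$ from Proposition \ref{p:cap}, and then take $\hat\bg$ and $O$ for $g=1$ and $L=4w+1$. All $\hat\bg$-minimal spheres and tori of area at most $L$ lie in $O$. They are thus $\bg$-minimal surfaces in $\inte N$, with the same Jacobi operators. Hence $\hat\bg$ has no $(1,L)$-obstacle, and its minimal tori of area at most $L$ are non-degenerate. Theorem \ref{t:main} and Proposition \ref{p:three} give three minimal tori in $\inte N$. The other ball contains three more.
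\end{proof}

\begin{proof}[Proof of Theorem \ref{t:genus}]
If there is no stable minimal sphere, the hypothesis excludes all obstacles. We then apply Theorem \ref{t:main} to the family of Theorem \ref{t:chu}, which has dimension $2g+3$.

Otherwise, take a ball $N$ from Lemma \ref{l:inner} and apply Proposition \ref{p:cap} with $L=2w+1$. A $(g,L)$-obstacle for $\hat\bg$ would be a stable surface of genus at most $g/2$ in $\inte N$. By hypothesis it would be a sphere, contrary to the choice of $N$. So Theorems \ref{t:main} and \ref{t:chu} give an element of $\cM_g(\hat\bg,L,2g+3)$. It lies in $O$, and is therefore $\bg$-minimal with the same index.

For the last assertion, recall that in positive scalar curvature every connected two-sided stable minimal surface is a sphere \cite{SY79}.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}\label{s:sharp}

(1) Give $S^3$ a smooth rotationally symmetric metric $dt^2+f(t)^2g_{S^2}$. Take $f$ concave, with $f=1$ on $[-T,T]$. The sectional curvatures $-f''/f$ and $(1-f'^2)/f^2$ are non-negative, and the slices have area at most $4\pi$. Theorem \ref{t:chu} gives an essential family with $L_g<8\pi+1$. By Lemma \ref{l:cut}(2), it has an essential restriction $\Phi$ whose members all have area less than $8\pi+2$.

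Let $\Sigma$ be a connected minimal surface, and put $s=\max_\Sigma t$. If $s\le T$, then $\{t\le s\}$ is weakly mean convex, and the strong maximum principle shows that $\Sigma$ is a slice. The same holds if $\min_\Sigma t\ge-T$. Any other $\Sigma$ crosses the cylinder $S^2\times[-T,T]$. By monotonicity it has area at least $cT$, where $c>0$ is independent of $T$. For large $T$ this exceeds $8\pi+2$.

\medskip
(2) Let $k$ be a metric of unit area on $F$, and consider $dt^2+f(t)^2k$ on $F\times(\R/2R\Z)$. Choose $f$ even, with a non-degenerate minimum $f(0)=1$, a maximum at $R$, and no other critical point. Take $R$ and $f(R)$ large, with $f$ varying slowly near $R$. Then balls of radius $2$ centred in $\{|t-R|\le1\}$ are almost Euclidean. By monotonicity, every minimal surface meeting this set has area greater than $3$, and the same is true for nearby metrics.

Fix a small $\tau>0$. For metrics close enough to the given one, the regions $\{|t|\le s\}$ with $\tau\le s\le R-1$ are strictly mean convex. So every minimal surface of area at most $3$ lies in $\{|t|\le\tau\}$. The strictly stable surface $F\times\{0\}$ persists under perturbation. Its first eigenfunction gives a mean convex foliation of a neighbourhood of uniform size. For small $\tau$, it is therefore the only minimal surface in $\{|t|\le\tau\}$.

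Let $\Phi$ have the single member $F\times\{\pm\tau\}$. This surface separates, has genus $g$, and has area less than $3$. Both of its components are $\pi_1$-injective. A neck can pinch only along a loop that is null-homotopic in $M$. On a $\pi_1$-injective surface such a loop bounds a disc, so only a part of genus $0$ is split off. Thus, throughout any pinch-off process, there remain two $\pi_1$-injective copies of $F$, possibly with singular points. Neither lies in a ball, so neither can shrink to a point. Hence $\Phi$ is essential. \qed

\appendix
\section{Proof of Lemma \ref{l:untwisted}}\label{s:appA}

Let $\{|t|\le2\rho\}$ be a tubular neighbourhood of $\Gamma$, with signed distance $t$ and projection $\pi$ onto $\Gamma$. Fix a small $\delta>0$, depending only on $\Gamma$ and the metric. Let $S$ be a punctate surface of genus $g$. Call $s\in(\rho,2\rho)$ \emph{admissible} for $S$ if:
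\begin{itemize}
\item $S$ is smooth near $\{|t|=s\}$ and meets it transversally, in curves of total length less than $\delta$;
\item outside a subset of $\Gamma$ of area less than $\delta$, each fibre of $\pi$ in $\{|t|\le s\}$ has its two endpoints on different sides of $S$.
\end{itemize}
If $\bF(S,\Gamma)$ is small, then $S$ has small area in $\{\rho\le|t|\le2\rho\}$, and one side of $S$ is close in volume to a side of $\Gamma$. By the coarea formula and Sard's theorem, the admissible values then have positive measure. This determines $r$.

For admissible $s$, let $K$ be the compact surface obtained from $S\cap\{|t|\le s\}$ by removing very small transversal balls about the singular points. Let $\bar K$ be the closed surface obtained by capping $\partial K$ with discs. Each circle of $\partial K$ projects into a small disc of $\Gamma$, and the union of these discs has small area. So $\pi|_K$ extends to a map $\bar K\to\Gamma$ that sends the caps into this union. A generic fibre outside the union and outside the exceptional set meets $K$ an odd number of times. Hence the extension has odd degree.

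By non-degeneracy of the cup product, $\pi^*$ is injective on $H^1(\Gamma;\Z_2)$; compare \cite[Lemma B.1]{CLW25}. Since $\fg(\bar K)\le g$, we get $\fg(\bar K)=g$ and $H_1(\bar K;\Z)=\cH(S)$. The map
\[
\pi_*:\cH(S)\to H_1(\Gamma;\Z)
\]
is an isomorphism mod $2$, so it is injective. It does not depend on $K$, because any two choices are contained in a third.

Finally, let $S=\Phi(x_0)$. Choose $s$ so that $\{|t|=s\}$ avoids $P(x_0)$, and choose a basis of loops in $\inte K\setminus P(x_0)$. For $x$ near $x_0$, the same $s$ is admissible for $\Phi(x)$, and the transported loops have projections homotopic to the original ones. Thus $\pi_*$ embeds the local system in a constant one, and its monodromy is trivial. \qed

\end{document}
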